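# A uniformly contractible ℝ³ of bounded geometry that is not hyperspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a complete, uniformly contractible Riemannian metric of bounded geometry on $\mathbb R^n$ that is not hyperspherical and whose Roe algebra has zero K-theory. This answers a question of Gromov in the negative. It also disproves Weinberger's conjecture on the Higson corona, and the coarse Novikov conjecture for uniformly contractible manifolds of bounded geometry.

## 1. Introduction

Let $N$ be a complete oriented Riemannian $n$-manifold.

- $N$ is *uniformly contractible* if for every $r$ there is $r'$ such that each $r$-ball contracts in the concentric $r'$-ball.
- $N$ has *bounded geometry* if its injectivity radius is bounded below and its curvature and all covariant derivatives of the curvature are bounded.
- $N$ is *hyperspherical* if for every $\varepsilon>0$ there is an $\varepsilon$-Lipschitz map $N\to S^n$ of nonzero degree that is constant outside a compact set.
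- $N$ is *hypereuclidean* if there is a proper Lipschitz map $N\to\mathbb R^n$ of nonzero degree. This implies hypersphericity.

Three conjectures predict that a uniformly contractible manifold of bounded geometry is large.

1. **Gromov's conjecture.** $N$ is hyperspherical, or even hypereuclidean. See [G], [D2, Problem 1] and [D1, §8].
2. **The coarse Novikov conjecture for such manifolds.** The coarse index map $K_*(N)\to K_*(C^*(N))$ to the K-theory of the Roe algebra is rationally injective [R, HR].
3. **Weinberger's conjecture.** The coboundary $\check H^{n-1}(\nu N;\mathbb Q)\to H^n_c(N;\mathbb Q)$ from the Higson corona is onto. See [R] and [D1, §8].

### Previous results

If $N$ has finite asymptotic dimension, or coarsely embeds in Hilbert space, then (2) holds by Yu [Y1, Y2], and $N$ is stably hyperspherical by Dranishnikov [D2].

Dranishnikov, Ferry and Weinberger [DFW] found uniformly contractible manifolds for which integral or mod $k$ versions of (1) and (2) fail. Their examples have unbounded geometry, and they leave the rational questions open even in that generality. Brunnbauer and Hanke [BH] found essential closed manifolds whose universal covers are not hyperspherical, but these covers are not contractible.

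Higson, Lafforgue and Skandalis [HLS] used expanders to disprove surjectivity of coarse assembly. Recent OpenAI preprints disprove rational injectivity of coarse assembly for coarse disjoint unions of finite graphs [O1, O2], and of reduced Baum–Connes assembly for a finitely generated group [O3]. These theorems do not decide (1)–(3), where the only class at stake is the fundamental class of a uniformly contractible manifold.

### The result

A bounded continuous function $f$ on $N$ has *vanishing variation* if, for each $r$,
$$\sup_{d(x,y)\le r}\|f(x)-f(y)\|\to0\quad\text{as }x\to\infty .$$
For a C\*-algebra $D$, let $\bar{\mathfrak c}(N,D)$ be the algebra of such functions with values in $D\otimes\mathbb K$. Its quotient $\mathfrak c(N,D)$ by $C_0(N,D\otimes\mathbb K)$ is the *stable Higson corona* of Emerson and Meyer [EM].

**Theorem.** *There are a complete, uniformly contractible Riemannian manifold $N_0$ of bounded geometry, diffeomorphic to $\mathbb R^3$, and a number $\varepsilon>0$ such that, for every $n\ge3$, the manifold $N=N_0\times\mathbb R^{n-3}$ has the following properties.*

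*(a) Every $\varepsilon$-Lipschitz map $N\to S^n$ that is constant outside a compact set has degree zero.*

*(b) $K_0(C^*(N))=K_1(C^*(N))=0$.*

*(c) The coboundary $\check H^{*}(\nu N;G)\to H_c^{*+1}(N;G)$ is zero for every abelian group $G$.*

*(d) The co-assembly boundary map $K_{*+1}(\mathfrak c(N,D))\to K_*(C_0(N,D))$ is zero for every $D$.*

Since $K_n(N)\cong H^n_c(N;\mathbb Z)\cong\mathbb Z$, all three conjectures fail in every dimension $n\ge3$. In particular, the Dirac operator of $N$ has coarse index zero. As $\varepsilon$ is independent of $n$, the manifold $N_0$ is not even stably hyperspherical in the sense of [D2].

Dimension three is the lowest possible for (b), because Riemannian planes have finite asymptotic dimension [FP]. We make no claim about universal covers of closed aspherical manifolds or about the maximal Roe algebra.

### Method

Emerson and Meyer [EM] showed that the dual Dirac construction reduces to a problem in coarse geometry. One needs a family of operators of vanishing variation, invertible at infinity, whose index is the Bott class. We build a manifold on which every such family can be averaged into an everywhere invertible family, without changing it at infinity. This proves (d), and the same averaging proves (a) and (c).

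The averages are taken over expanders. The use of the projection onto functions constant on expanders goes back to [HLS]. Growing expander fibres joined by twisted matchings, and the resulting homomorphism of Roe algebras, appear in [O1]. Step 2 of Section 6 is a variant of that transfer argument.

The new ingredient is geometric. Arbitrarily large Euclidean regions anywhere in a manifold already make it hyperspherical, so the expanders must be present everywhere and at all scales. They must also preserve uniform contractibility. We achieve this by a recursive subdivision that threads a copy of the manifold's own dual graph through it, and then repeatedly replaces that copy by covering graphs. The nested handlebodies are reminiscent of Semmes's metrics on $\mathbb R^3$ [S].

We use standard PL topology [RS], including the fact that a PL triangulation of the boundary of a compact PL manifold extends over the manifold [A].

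## 2. Subdividing along a graph

Let $\Delta$ be a tetrahedron. Fix a simplicial 3-polytope $Q$ with five distinguished 2-faces, called *ports*, such that no 2-face meets two different ports. Let $m_0$ be the number of 2-faces of $Q$.

A *tiling* $K$ of a PL 3-manifold is a locally finite regular cell decomposition with the following structure.

- Each closed 3-cell, or *tile*, is PL identified with $\Delta$ or $Q$, with cells corresponding to faces. The identifications agree affinely on shared faces.
- Tiles of type $Q$ are called *blocks*. Two distinct blocks are disjoint or intersect in exactly one 2-face, which is a port of both.

We also write $K$ for the set of tiles. The *block graph* $\Gamma(K)$ has the blocks as vertices, and two blocks are adjacent if they meet.

For a vertex $v$ of $K$, let $\varphi_v$ be the function on the 2-skeleton that is affine on triangles, equals $1$ at $v$, and vanishes at the other vertices. If $\varphi_v(x)>0$, then every tile containing $x$ contains $v$.

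Suppose a tiling $K'$ subdivides $K$. Each tile $\sigma\in K'$ is a *child* of the tile $p\sigma\in K$ containing it, its *parent*. The *trace* of $\sigma$ is $\sigma\cap\partial(p\sigma)$. Children of different parents meet only in their traces. We call $\sigma$ *thin* if every $\varphi_v$ varies by at most $1/10$ on its trace.

A *graph over $K$* is a simple graph $\Gamma'$ of degree at most five, with a map $p$ from its vertices to tiles. Each edge is of one of two kinds:

- *internal*: its endpoints have the same image;
- *crossing*: its endpoints have distinct images, and it is assigned a common 2-face of those images.

**Lemma 1.** *For each $m$ there are an integer $M\ge2$ and a finite list of subdivisions of $\Delta$ and $Q$ with the following property. Let $\Gamma'$ be a graph over a tiling $K$ of $S^3$, with at most $m$ vertices over each tile. Then subdividing the tiles according to the list gives a tiling $K'$ with $\Gamma(K')=\Gamma'$, in which $p$ gives the parents of the blocks, and:*

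1. *Each tile has at most $M$ children. One of them is a tetrahedron in its interior.*
2. *The trace of a block consists of one port for each of its crossing edges. That port lies in the interior of the assigned face.*
3. *Every child is thin, except possibly blocks with at least two crossing edges.*
4. *If $\tau\in K$ is a tetrahedron, each vertex of $\tau$, and each edge of $K'$ contained in an edge of $\tau$, lies in exactly one child of $\tau$.*

*Proof.* Subdivide every triangle of $K$ into $k^2$ small triangles in the standard way. Choose $k=k(m)\ge10$ so that each triangle contains $5m$ pairwise disjoint small triangles on which all three barycentric coordinates exceed $1/k$. Reserve a different one of these for each crossing edge assigned to that face. We extend this subdivision over each tile $\tau$.

If $\tau$ is a block, put $\tau^-=\tau$. If $\tau$ is a tetrahedron with barycentric coordinates $x_i$, consider the small tetrahedra
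$$T_a=\{x: kx_i\ge a_i\text{ for all }i\},$$
where $a\in\mathbb Z_{\ge0}^4$ has sum $k-1$ and at most two nonzero entries. Declare them to be children. This ensures (4). Each $T_a$ meets $\partial\tau$ in a disc made of two or three of its faces, and misses the reserved triangles. Two of them meet in at most one vertex, which lies on $\partial\tau$. Removing them one at a time therefore leaves a PL ball $\tau^-$ with triangulated boundary.

Embed properly in $\tau^-$ the graph formed by the vertices over $\tau$, their internal edges, and half of each of their crossing edges. Each half-edge should end at the centre of its reserved triangle. Take a regular neighbourhood that meets $\partial\tau^-$ exactly in those triangles. Cut it along one meridian disc for each internal edge, and parametrize each meridian disc as a triangle.

This gives one ball for each vertex, with at most five disjoint marked triangles on its boundary. By the disc theorem, we can identify the ball with $Q$ so that the marked triangles correspond affinely to ports. There is no orientation obstruction, since each triangle may be reflected. These balls are the new blocks, and (2) holds.

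The closure $R$ of their complement in $\tau^-$ is a compact PL 3-manifold. Its boundary is already triangulated. This triangulation is simplicial, because a simplex of $\partial Q$ with all its vertices in ports lies in a single port. Extend it over $R$, and take two barycentric subdivisions relative to $\partial R$. Then each tetrahedron of $R$ meets $\partial R$ in a single simplex or not at all, and some tetrahedron misses $\partial R$. These tetrahedra are the remaining children.

A triangle of $\partial R$ is a small triangle of $\partial\tau$, a face of some $T_a$, or a face of a new block. In the last case it meets $\partial\tau$ within at most one port. Thus the trace of each child not excepted in (3) lies in one small triangle or in one $T_a$. Barycentric coordinates vary by at most $1/k$ there, which proves (3).

There are finitely many possibilities for the graph over a tile together with its reserved triangles. Making the choices once for each possibility gives the finite list and $M$. ∎

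## 3. The manifold

### Expanders

Put $q=27$. Fix a tower of $q$-sheeted coverings
$$F_0\leftarrow F_1\leftarrow F_2\leftarrow\cdots$$
of finite connected simple cubic graphs with girth tending to infinity and a uniform spectral gap $\lambda>0$. Thus every Hilbert-space-valued function $h$ on $F_a$, with mean $\bar h$, satisfies
$$\lambda\sum_{v}\|h(v)-\bar h\|^2\le\sum_{\text{edges }uv}\|h(u)-h(v)\|^2. \tag{1}$$

For example, the principal congruence subgroup of level $3$ in $SL_2(\mathbb Z)$ is free of rank three. Identify it with the fundamental group of the 1-skeleton of a tetrahedron, and take the covers given by the levels $3^a$. The gap follows from Selberg's theorem [L]. The girth tends to infinity because the subgroups are nested and normal with trivial intersection.

After discarding initial terms, assume that $F_0$ has no triangles and that $|F_0|>m_0$. Fix $m=q+|F_0|$ in Lemma 1.

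### The recursion

We construct tilings $L_0,L_1,\dots$ of $S^3$, each subdividing the previous one. The vertices of $\Gamma_t=\Gamma(L_t)$ will be partitioned into *clouds*. Each cloud has an *age* $a\ge0$ and spans a copy of $F_a$. The age of a block is that of its cloud. Edges between different clouds are *bridges*.

Start with the boundary $L_0$ of the 4-simplex, which has no blocks. Given $L_t$, perform three steps.

**Cover.** Form a $q$-sheeted covering $\widehat\Gamma_t\to\Gamma_t$. Over a cloud of age $a$ use $F_{a+1}\to F_a$, and give the resulting cloud age $a+1$.

Over each bridge we may choose any bijection of fibres, and we choose as follows. List the embedded cycles of $\Gamma_t$ that contain a bridge in order of nondecreasing length. Select a cycle whenever it shares no edge with a previously selected one. On each selected cycle, adjust the bijection over one bridge so that the monodromy has no fixed point. Then:

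> (∗) Every cycle containing a bridge shares an edge with a cycle of no greater length that has no closed lift.

**Add.** For each tile $\tau\in L_t$, add a new cloud $F_0$ of age zero. Add two kinds of bridges.

- For each 2-face, join the new clouds of the two incident tiles by a bridge.
- For each age-zero cloud of $\Gamma_t$, choose a block $\beta$ in it and a lift $\hat\beta\in\widehat\Gamma_t$. Join $\hat\beta$ to the new cloud of the tile $\beta$.

Since $|F_0|>m_0$, the new bridges can be chosen pairwise disjoint. Call the resulting graph $\Gamma_{t+1}$.

A vertex has three cloud edges, acquires at most one bridge at age zero, and acquires at most one more at age one. So degrees are at most five. A cycle through a new bridge enters and leaves a new cloud by disjoint edges. By induction, $\Gamma_{t+1}$ is therefore simple and has no triangles.

**Subdivide.** Send each vertex of $\widehat\Gamma_t$ to the block it covers, and the new cloud of $\tau$ to $\tau$. Lifted edges cross the corresponding ports. New bridges of the first kind cross the corresponding faces. All other edges are internal. Lemma 1 now gives $L_{t+1}$.

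The following properties are immediate from the construction and Lemma 1.

- **(P1)** A child that is not thin is a block of positive age.
- **(P2)** The parent of a block of age $a>0$ is a block of age $a-1$. Every tile meeting a block of positive age has a block as its parent.
- **(P3)** The block graph has no triangles, and the ages of adjacent blocks differ by at most one.

For the second part of (P2), note that the trace of a block of positive age lies in the interiors of ports shared by two blocks.

**Lemma 2.** *For each $\ell$ there is $A(\ell)\ge1$, independent of $t$, such that no cycle of length at most $\ell$ in $\Gamma_t$ contains a block of age at least $A(\ell)$.*

*Proof.* Choose $a_0\ge1$ such that $F_a$ has girth greater than $\ell$ for $a\ge a_0$. Put $b=\ell\,5^{\ell+1}$ and $A(\ell)=a_0+2\ell+b+1$.

Suppose $c_0$ is a cycle contradicting the statement. Its successive projections $c_i$ in $\Gamma_{t-i}$, for $0\le i\le b$, are closed non-backtracking walks. All vertices within distance $\ell$ of $c_i$ have age at least $a_0$.

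Let $n_i$ count the pairs consisting of a position on $c_i$ and a closed walk of length at most $\ell$ based there. Then $1\le n_i<b$. By uniqueness of path lifting, projection injects the pairs counted by $n_i$ into those counted by $n_{i+1}$.

The edges of $c_{i+1}$ contain an embedded cycle of length at most $\ell$. By the choice of $a_0$, this cycle contains a bridge. By (∗), some closed walk of length at most $\ell$ based on $c_{i+1}$ has no closed lift. Hence $n_0<n_1<\dots<n_b$, which is impossible. ∎

**Lemma 3.** *Every vertex of every $L_t$ lies in at most $2M^3$ tiles.*

*Proof.* For a vertex or edge $c$, let $w(c)$ be the number of tetrahedra containing $c$, plus $M$ times the number of blocks containing $c$. We show by induction that $w\le2M^2$ on edges and $w\le2M^3$ on vertices. This holds for $L_0$.

No block of $L_{t+1}$ meets the 1-skeleton of $L_t$. By Lemma 1(4), the weight of an old vertex therefore does not increase, and a new edge contained in an old edge $e$ has weight at most $w(e)$. A new vertex in the interior of $e$ has weight at most $Mw(e)\le2M^3$. Every other new vertex or edge lies in at most two old tiles, so it has weight at most $2M^2$. ∎

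### The limit

For each $T$, use Lemma 1(1) to choose tetrahedra $\sigma^T_j\in L_{T-j}$, for $0\le j\le T$, with $\sigma_j^T\subset\operatorname{int}\sigma_{j+1}^T$.

For fixed $j$, consider the ball $\sigma_j^T$ together with its $j$ successive subdivisions, the marked tiles $\sigma_0^T,\dots,\sigma_{j-1}^T$, and the clouds and ages of its blocks. By (P2), these clouds have age less than $j$ and lie entirely in $\sigma_j^T$. There are finitely many isomorphism types of such data.

König's lemma gives a compatible sequence of these types, and hence nested balls $\sigma_0\subset\sigma_1\subset\cdots$, each in the interior of the next. Their union $N_0$ is homeomorphic to $\mathbb R^3$, as it is a monotone union of open 3-cells [B]. It carries tilings
$$K_0,K_1,K_2,\dots,\qquad K_j\text{ subdividing }K_{j+1}.$$
Note that the index now increases as the tiling gets coarser. We call $j$ the *level* of a tile of $K_j$.

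Every finite configuration in these tilings occurs in $L_T,L_{T-1},\dots$ for some $T$. Hence (P1)–(P3) and Lemmas 2 and 3 hold for the $K_j$.

### The Riemannian metric

Give each tetrahedron in the barycentric subdivision of $K_0$ the regular unit metric. By Lemma 3, this complex has finitely many isomorphism types of vertex stars.

Off the 1-skeleton, the metric is smooth and flat. Near an open edge it has the form $dz^2+dr^2+\kappa^2r^2d\theta^2$ with $\theta\in\mathbb R/2\pi\mathbb Z$. We use $(z,r\cos\theta,r\sin\theta)$ as a chart there. A small punctured ball about a vertex is then, by radial dilation, a smooth product of an interval and a 2-sphere. Choose a diffeomorphism of this sphere with $S^2$, once for each type of star, and cone it to obtain a chart at the vertex.

Patch the flat metric with the Euclidean metrics of these charts, using fixed cutoff functions of the distances to edges and vertices. Only finitely many compact local models occur. The resulting smooth metric is therefore bi-Lipschitz to the piecewise flat one, complete, and of bounded geometry. By uniqueness of smooth structures in dimension three, $N_0$ is diffeomorphic to $\mathbb R^3$.

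Let $d_j$ be the graph metric on $K_j$ in which distinct tiles are adjacent if they intersect. The parent map is 1-Lipschitz. A tile of level $j$ is a connected union of at most $M^j$ tiles of level zero. For each fixed $j$, the tiles of $K_j$ thus have uniformly bounded diameter, and $(K_j,d_j)$ is quasi-isometric to $N_0$.

## 4. Uniform contractibility

We show that passing to parents shrinks distances, except along old blocks. Lemma 2 shows that old blocks locally form trees.

**Lemma 4.** *Let $\tau_0,\dots,\tau_s$ be a $d_j$-geodesic with $s\ge2$, and suppose that $d_{j+1}(p\tau_0,p\tau_s)=s$. Then $\tau_1,\dots,\tau_{s-1}$ are blocks of positive age, and $p\tau_0,\dots,p\tau_s$ is a path in $\Gamma(K_{j+1})$.*

*Proof.* The parents form a geodesic. For $0<i<s$, the tiles $p\tau_{i-1}$ and $p\tau_{i+1}$ are therefore disjoint, and both meet the trace of $\tau_i$.

At any point of that trace, some $\varphi_v$ is at least $1/3$. If $\tau_i$ were thin, this $\varphi_v$ would be positive on the whole trace. Both disjoint tiles would then contain $v$, a contradiction. Now apply (P1) and (P2). ∎

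**Lemma 5.** *The union of a family of pairwise intersecting tiles of $K_j$ lies in one tile of $K_{j+1}$, in two adjacent blocks of $K_{j+1}$, or in the open star of a vertex of $K_{j+1}$. Each of these sets is contractible.*

*Proof.* If the family contains a block of positive age, then the parents are pairwise intersecting blocks by (P2). By (P3) there are at most two of them.

Otherwise all members are thin. We may assume that two members $\sigma,\sigma'$ have different parents. Choose $x\in\sigma\cap\sigma'$ and a vertex $v$ with $\varphi_v(x)\ge1/3$. Every member has a parent different from $p\sigma$ or from $p\sigma'$, so its trace meets the trace of $\sigma$ or of $\sigma'$. Hence $\varphi_v\ge1/3-2/10>0$ on every trace, and every parent contains $v$. Each member lies in the union of its trace and the interior of its parent, so it lies in the open star of $v$.

The open star is the union of the open cells whose closures contain $v$. In a regular cell complex it deformation retracts to the order complex of those cells, which is a cone. ∎

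**Proposition 6.** *$N_0$ is uniformly contractible.*

*Proof.* Fix an integer $r\ge1$. Let $\mathcal B\subset K_0$ have $d_0$-diameter at most $r$, and put $\mathcal B_j=p^j\mathcal B$. It suffices to enclose $\bigcup\mathcal B$ in a contractible set whose diameter is bounded in terms of $r$. Set
$$A'=A(2r+1)+2r,\qquad P=A'+2,\qquad J=rP.$$

*Case 1: for some $j\le J$, the family $\mathcal B_j$ contains a block $x$ of age at least $A'$.*

Let $y\in\mathcal B_j$. The numbers $s_i=d_{j+i}(p^ix,p^iy)$ are nonincreasing, and $s_0\le r$. So for some $i<r$, either $s_i\le1$ or $s_{i+1}=s_i\ge2$. By (P2) or Lemma 4 respectively, $p^{i+1}x$ and $p^{i+1}y$ are joined by a path of length at most $r$ in the block graph. By the choice of $A'$, the blocks on this path keep positive age as we project it to level $j+r$.

Thus $\mathcal B_{j+r}$ lies in the ball of radius $r$ about $p^rx$ in the block graph. All blocks in this ball have age at least $A(2r+1)$. If the subgraph spanned by the ball were not a tree, it would contain a cycle of length at most $2r+1$, contrary to Lemma 2. The union of these blocks therefore consists of balls glued along disjoint discs in the pattern of a tree. It is contractible.

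*Case 2: there is no such block.*

Take two tiles of $\mathcal B$. Suppose the distance between their ancestors has a constant value $s\ge2$ at levels $i,\dots,i+P$, where $i+P\le J$. Join the ancestors at level $i$ by a geodesic $\tau_0,\dots,\tau_s$. Its next $P$ projections are also geodesics.

By Lemma 4, $p^h\tau_1$ is a block of positive age for $0\le h<P$. So $p\tau_1$ has age at least $P-1$. By the same lemma, $p\tau_0\in\mathcal B_{i+1}$ is a block adjacent to it, and hence has age at least $P-2=A'$. This contradicts the assumption of Case 2.

Consequently the distance drops at least once in every $P$ steps until it is at most one. The members of $\mathcal B_J$ intersect pairwise, and Lemma 5 gives a contractible set containing them.

In both cases the contractible set is covered by tiles of a single level $j'\le J+r$, whose mutual $d_{j'}$-distances are at most $2r$. Its diameter is therefore bounded in terms of $r$. ∎

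It follows that $N=N_0\times\mathbb R^{n-3}$ is uniformly contractible and has bounded geometry.

## 5. Averaging

### Clouds and links

Let $W$ be the graph with vertex set $\bigsqcup_{j\ge1}K_j$, in which each tile is joined to its parent and to the tiles of the same level with which it shares a 2-face. It is connected and has bounded degree.

For $\tau\in K_j$ with $j\ge1$, take the new cloud of $\tau$ in $\Gamma(K_{j-1})$ and lift it $j-1$ times. This gives a cloud
$$C_\tau\subset\Gamma(K_0),\qquad C_\tau\cong F_{j-1}.$$
Its blocks lie in $\tau$. The clouds $C_\tau$, for $\tau\in W$, are pairwise disjoint sets of blocks.

Call $\tau,\tau'\in W$ *linked* if a bridge joins $C_\tau$ to $C_{\tau'}$. By construction there are two kinds of links:

- tiles of the same level that share a 2-face are linked;
- each tile of level at least two is linked to one of its children.

In either case, let $j$ be the smaller level. The original bridge lifts to $q^{j-1}$ disjoint edges of $\Gamma(K_0)$. Hence:

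> (∗∗) Linked clouds are joined by a matching that covers at least the fraction $\theta=1/(q|F_0|)$ of each cloud.

The children of a tile are connected through shared 2-faces. So are the tiles containing a given vertex. Thus the endpoints of any edge of $W$ are joined by at most $M$ links, and two intersecting tiles of the same level are joined by at most $2M^3$ links.

### The averaging maps

Choose a point $x_b$ in each block $b\in K_0$. Points in adjacent blocks are at distance at most some $\rho_0$. Let $f$ be a bounded continuous function from $N_0$ to a C\*-algebra, and write $|a|^2=a^*a$. Put
$$E_\tau f=\frac1{|C_\tau|}\sum_{b\in C_\tau}f(x_b),\qquad
\omega_\tau(f)=\max_{b\in C_\tau,\ b'\sim b}\|f(x_b)-f(x_{b'})\|,$$
where $\sim$ denotes adjacency in $\Gamma(K_0)$.

Represent the algebra faithfully, and apply (1) to $b\mapsto f(x_b)\xi$ for unit vectors $\xi$. With $c_1^2=3/(2\lambda)$, this gives
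$$\big\|E_\tau\big(|f-E_\tau f|^2\big)\big\|\le c_1^2\,\omega_\tau(f)^2. \tag{2}$$
By Cauchy–Schwarz, the mean of $f$ over a subset of $C_\tau$ of proportion at least $\theta$ is within $c_1\theta^{-1/2}\omega_\tau(f)$ of $E_\tau f$. Apply this to the two ends of the matching in (∗∗). For linked tiles we obtain
$$\|E_\tau f-E_{\tau'}f\|\le(1+c_1\theta^{-1/2})\big(\omega_\tau(f)+\omega_{\tau'}(f)\big). \tag{3}$$

For $\tau\in K_j$, let $U_\tau$ be the complement of the union of the level-$j$ tiles disjoint from $\tau$. It is an open neighbourhood of $\tau$. Choose a partition of unity $(\psi_\tau)_{\tau\in K_j}$ subordinate to these sets, and define
$$\Phi_jf(x)=\sum_{\tau\in K_j}\psi_\tau(x)\,E_\tau f\qquad(j\ge1).$$
For functions on $N=N_0\times\mathbb R^{n-3}$, apply $\Phi_j$ in the first variable. Put $\ell_0=M+2M^3$. Let $\Omega_j(f)$ be the supremum of $\omega_\tau(f(\cdot,y))$ over all $y\in\mathbb R^{n-3}$ and all $\tau\in W$ of level at least $j-\ell_0$.

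**Proposition 7.** *There are constants $c$ and $\rho_1,\rho_2,\dots$, depending only on $N_0$, such that:*

1. *$\Phi_jf(x)$ is a convex combination of values of $f$ within distance $\rho_j$ of $x$. For any compact $Z\subset N$ and all large $j$, no value of $f$ on $Z$ is used.*
2. *We have*
$$\|\Phi_{j+1}f-\Phi_jf\|\le c\,\Omega_j(f),\qquad
\big\|\Phi_j(|f|^2)-|\Phi_jf|^2\big\|\le c^2\,\Omega_j(f)^2 .$$
3. *If $f$ has vanishing variation, then $\Phi_jf-f$ vanishes at infinity for each $j$, and $\Omega_j(f)\to0$. If $f$ vanishes at infinity, then $\|\Phi_jf\|\to0$.*

*Proof.* The cloud $C_\tau$ lies in $\tau$, and tiles of a fixed level have bounded diameter. This gives $\rho_j$. A compact subset of $N_0$ contains only finitely many of the points $x_b$, and the clouds are disjoint. So clouds of high level have no point $x_b$ in it. This proves part 1, and part 3 follows from the same two observations.

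For part 2, fix a slice, a point $x\in N_0$ and a tile $\tau\in K_j$ containing $x$. Let $\tau'$ have level $j$ or $j+1$, with $\psi_{\tau'}(x)>0$. Then $\tau'$ meets $\tau$ or $p\tau$ respectively, so it is joined to $\tau$ by at most $\ell_0$ links. By inequality (3), all these means $E_{\tau'}f$ lie within a fixed multiple of $\Omega_j(f)$ of one another. This gives the first estimate.

The second estimate follows from this, inequality (2), and the identity
$$\Phi_j(|f|^2)(x)-|\Phi_jf(x)|^2=\sum_{\tau'\in K_j}\psi_{\tau'}(x)\Big(E_{\tau'}\big(|f-E_{\tau'}f|^2\big)+|E_{\tau'}f-\Phi_jf(x)|^2\Big).\qquad∎$$

The proposition also applies to functions with values in any Euclidean space, with the same constants. To see this, regard a vector as a matrix with one nonzero column.

### Proof of (a)

Let $f:N\to S^n\subset\mathbb R^{n+1}$ be $\varepsilon$-Lipschitz and equal to $s_0$ outside a compact set. Put $f_0=f$ and $f_j=\Phi_jf$. Since $\Omega_j(f)\le\rho_0\varepsilon$, Proposition 7 gives, for all $j\ge0$,
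$$1-|f_j|^2\le(c\rho_0\varepsilon)^2,\qquad |f_{j+1}-f_j|\le\max(c\rho_0,\rho_1)\,\varepsilon .$$
Choose $\varepsilon$, independently of $n$, so that both right sides are at most $1/2$. Then $|f_j|>1/2$, and the straight homotopy from $f_j$ to $f_{j+1}$ avoids the origin.

Each $f_j$ equals $s_0$ outside a compact set, and $f_j\equiv s_0$ for large $j$. Concatenate these finitely many homotopies and project radially to $S^n$. This is a compactly supported null-homotopy of $f$, so $\deg f=0$. ∎

### Proof of (d)

It suffices to lift projections to projections, and unitaries to invertibles, from matrices over the unitization of $\mathfrak c(N,D)$ to matrices over the unitization of $\bar{\mathfrak c}(N,D)$.

Lift a projection to a self-adjoint function $f$ of vanishing variation. Then $f^2-f$ vanishes at infinity. The map $\Phi_j$ preserves the constant scalar part, so by Proposition 7 each $g_j=\Phi_jf$ is another self-adjoint lift. Moreover,
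$$\|g_j^2-g_j\|\le c^2\Omega_j(f)^2+\|\Phi_j(f^2-f)\|\longrightarrow0 .$$
For large $j$, functional calculus turns $g_j$ into a projection that lifts the given one.

If $f$ lifts a unitary, the same estimate applied to $f$ and $f^*$ gives $\|g_j^*g_j-1\|\to0$ and $\|g_jg_j^*-1\|\to0$. So $g_j$ is an invertible lift for large $j$. ∎

### Proof of (c)

Let $hN=N\cup\nu N$ be the Higson compactification. Its continuous functions are exactly the functions of vanishing variation on $N$.

Every Čech class on $\nu N$ is pulled back along a map $u:\nu N\to Y$ to a finite polyhedron $Y\subset\mathbb R^d$. Extend $u$ to $f:hN\to\mathbb R^d$. The function $h=\operatorname{dist}(f,Y)$ on $N$ vanishes at infinity. By Proposition 7 and Cauchy–Schwarz,
$$\sup_N\operatorname{dist}(\Phi_jf,Y)\le c\,\Omega_j(f)+\|\Phi_jh\|\longrightarrow0 .$$
Each $\Phi_jf$ extends to $hN$ and agrees with $u$ on $\nu N$. For large $j$, compose it with a neighbourhood retraction onto $Y$. This extends $u$ to a map $hN\to Y$. The class therefore extends over $hN$, and its coboundary is zero. ∎

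## 6. The Roe algebra: proof of (b)

The coarse Mayer–Vietoris sequence gives $K_*(C^*(Y\times\mathbb R))\cong K_{*-1}(C^*(Y))$ [HRY]. Also, the K-theory of the Roe algebra is a coarse invariant. It therefore suffices to treat $X=(K_0,d_0)$.

Let $H$ be a separable infinite-dimensional Hilbert space, and let $Y$ be a connected graph of bounded degree. The uniform Roe algebra $C_u^*(Y)$ is the norm closure of the finite propagation operators on $\ell^2Y$. The Roe algebra $C^*(Y)$ is the norm closure of the finite propagation operators on $\ell^2Y\otimes H$ with compact matrix entries. It is the closed span of the operators $a(u\otimes1)$ with $a\in\ell^\infty(Y,\mathbb K)$ and $u\in C_u^*(Y)$.

**Step 1: $K_*(C^*(W))=0$.** This is the usual Eilenberg swindle. The parent map $p:W\to W$ is 1-Lipschitz and finite-to-one, and it moves each vertex by distance one. Each vertex lies in the image of only finitely many powers of $p$.

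Choose an isometry $S$ of $\ell^2W\otimes H$ that maps $\delta_\tau\otimes H$ into $\delta_{p\tau}\otimes H$ for every $\tau$. The stated properties of $p$ show that
$$\Psi(T)=\bigoplus_{i\ge0}S^iTS^{*i}$$
has finite propagation and compact entries whenever $T$ does. Thus $\Psi$ is a homomorphism into the Roe algebra formed with $H^{\oplus\infty}$.

It is the orthogonal sum of the corner inclusion $\iota$ and the conjugate of $\Psi$ by $S\otimes\text{shift}$. This isometry has finite propagation, so it is a multiplier, and conjugation by it acts trivially on K-theory. Hence $\Psi_*=\iota_*+\Psi_*$. Since $\iota_*$ is an isomorphism, the K-groups vanish.

**Step 2: transfer from $W$ to $X$.** Define an isometry
$$V:\ell^2W\to\ell^2X,\qquad V\delta_\tau=|C_\tau|^{-1/2}\sum_{b\in C_\tau}\delta_b .$$
Consider the direct sum of the Laplacians of the clouds, extended by the identity on the remaining tiles. It has propagation one. By (1), zero is isolated in its spectrum. The projection $\Pi=VV^*$ onto its kernel therefore belongs to $C_u^*(X)$.

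Let $\mathcal A$ be the C\*-algebra of operators $u$ on $\ell^2W$ with $VuV^*\in C_u^*(X)$. For $a\in\ell^\infty(W)$, let $\tilde a$ equal $a(\tau)$ on $C_\tau$ and zero off the clouds. Then $VaV^*=\tilde a\Pi$, so $\ell^\infty(W)\subset\mathcal A$.

Let $t$ be a partial bijection of $W$ that moves each point of its domain along a link, and let $u_t$ be its partial isometry. The matchings in (∗∗) from $C_\tau$ to $C_{t\tau}$ define a partial isometry $e_t$ on $\ell^2X$ of propagation one. We have
$$V^*e_tV=u_ta,$$
where $a\in\ell^\infty(W)$ satisfies $\theta\le a\le1$ on the domain of $t$. Since $\Pi e_t\Pi\in C_u^*(X)$, it follows that $u_ta\in\mathcal A$, and hence $u_t\in\mathcal A$.

The links form a graph of bounded degree whose metric is bi-Lipschitz to that of $W$. So the operators $u_t$ and $\ell^\infty(W)$ generate $C_u^*(W)$, and $C_u^*(W)\subset\mathcal A$. Finally, $(V\otimes1)a=\tilde a(V\otimes1)$ also holds for $a\in\ell^\infty(W,\mathbb K)$. Conjugation by $V\otimes1$ therefore defines a homomorphism $C^*(W)\to C^*(X)$.

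**Step 3: conclusion.** The inclusion of $X_1=(K_1,d_1)$ in $W$ is Lipschitz. It gives homomorphisms
$$C^*(X_1)\longrightarrow C^*(W)\longrightarrow C^*(X).$$
The composite is conjugation by an isometry that sends $\delta_\tau\otimes H$ to vectors supported on the children of $\tau$. This isometry covers a coarse equivalence $X_1\to X$, so it induces an isomorphism on K-theory [HRY]. By Step 1, this isomorphism factors through zero. Hence $K_*(C^*(X))=0$, which completes the proof of the Theorem. ∎
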